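\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\floor}[1]{\left\lfloor #1 \right\rfloor}
\newcommand{\setcond}[2]{\left\{ #1 \;\middle\vert\; #2 \right\}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\ones}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Sch}{Sch}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}

\title{On the exact maximum size and the number of\\ sum-free subsets of the lattice cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every $d\geq 2$ and all sufficiently large $n$, we find the exact maximum size $M$ of a sum-free subset of $\{1,\ldots,n\}^d$, together with all sets attaining it. For $d=2$ the answer is $\floor{3n(n+1)/5}$. For $d\geq3$ the extremal sets consist of the points between two parallel hyperplanes and a further $\Theta(n^{d-1})$ points on the boundary of the cube. We also prove stability, and obtain an asymptotic formula for the number of sum-free subsets. This number is $\Theta(2^M)$, which proves a conjecture of Elsholtz and Rackham in a stronger form.
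\end{abstract}

\section{Introduction}

A \emph{Schur triple} in an abelian group is a solution of $p+q=p'$, and a set containing no Schur triple is \emph{sum-free}. We study the sum-free subsets of the lattice cube
\[Q:=\{\iota,\iota+1,\ldots,n\}^d,\qquad \iota\in\{0,1\},\]
where $d\geq2$ is fixed. Both values of $\iota$ occur in the literature, and at our level of precision they give different problems, so we treat both. Let $M$ be the largest size of a sum-free subset of $Q$.

Write $\sigma(x):=\sum_i x_i$. Let $u=u_d^*$ maximize the volume of $\setcond{x\in[0,1]^d}{u\leq\sigma(x)<2u}$, and let $c_d^*$ be this volume. The question of finding $M$ goes back to Aydinian and Cameron. For $Q=\{1,\ldots,n\}^2$, Cameron~\cite{C02} gave a construction of size $\floor{3n(n+1)/5}$, and Elsholtz and Rackham~\cite{ER17} showed that it is optimal to within $O(n)$. Lepsveridze and Sun~\cite{LS23} proved $M\sim c_d^*n^d$ for $d=3,4$. Keevash and Lim~\cite{KL26} then proved
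\[M=c_d^*n^d+O(n^{d-1})\]
in every dimension.

We replace this estimate by an exact result. The summands of a Schur triple in $Q$ lie in $Q^-:=\{\iota,\ldots,n-\iota\}^d$, and their sum lies in $Q^+:=\{2\iota,\ldots,n\}^d$. So for each integer $1\leq m\leq dn$, the set
\[T_m:=Q\setminus\Big(\setcond{p\in Q^-}{\sigma(p)<m}\cup\setcond{p\in Q^+}{\sigma(p)\geq 2m}\Big)\]
is sum-free.

\begin{thm}\label{thm:main}
Let $d\geq2$ and let $n$ be sufficiently large. Every sum-free subset of $Q$ of maximum size is equal to $T_m$ for some integer $m=un+O(1)$. In particular, $M=\max_m|T_m|$.
\end{thm}

If $\iota=0$ or $d=2$, these extremal sets are simply $\setcond{p\in Q}{m\leq\sigma(p)<2m}$. If $\iota=1$ and $d\geq3$, then $u>1$ and they contain $\Theta(n^{d-1})$ further points, for instance all points with a coordinate equal to $n$. A closed formula for $|T_m|$ appears in \eqref{eq:size}. To state two consequences, let $f_d$ denote the density of a sum of $d$ independent uniform variables on $[0,1]$.

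\begin{cor}\label{cor:size}
Let $Q=\{1,\ldots,n\}^d$ with $d\geq2$. Then
\[M=c_d^*n^d+\Big(d(1-c_d^*)-\frac{d-1}{2}f_d(2u)\Big)n^{d-1}+O(n^{d-2}).\]
If $d=2$ and $n$ is sufficiently large, then $M=\floor{3n(n+1)/5}$.
\end{cor}

Keevash and Lim left the stability and counting versions of their theorem open. Our next two results settle them.

\begin{thm}\label{thm:stability}
For $d\geq2$ there is $c>0$ such that the following holds for large $n$. If $S\subseteq Q$ is sum-free and $|S|=M-\delta n^d$, then $\min_m|S\triangle T_m|=O(\sqrt\delta\,n^d)$. If $\delta\leq c/n$, then $\min_m|S\triangle T_m|=O(M-|S|)$.
\end{thm}

\begin{thm}\label{thm:count}
Let $d\geq2$. All but at most $2^{M-\Omega(n/\log n)}$ of the sum-free subsets of $Q$ are contained in some $T_m$. The number of sum-free subsets of $Q$ is
\[(1+o(1))\sum_{m=1}^{dn}2^{|T_m|}=\Theta(2^M).\]
\end{thm}

For $d=2$, qualitative stability is due to Liu, Wang, Wilkes and Yang~\cite{LWWY}, and we use their result in that case. For $d=1$, the bound $O(2^M)$ is the Cameron--Erd\H{o}s conjecture, proved by Green~\cite{G04} and Sapozhenko~\cite{S08}. Elsholtz and Rackham~\cite[Conjecture~2]{ER17} predicted the count $2^{c_d^*n^d+O(n^{d-1})}$ for all $d$, and Ghosal~\cite{Gh25} confirmed this for $d=2$. Theorem~\ref{thm:count} proves the conjecture and reduces the uncertainty from a factor $2^{O(n^{d-1})}$ to a factor $1+o(1)$, which is new also for $d=2$.

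Our starting point is the linear program of Lepsveridze and Sun, whose variables are the sizes of one-dimensional fibers. Keevash and Lim built an approximate dual solution from their joint mixability theorem (Theorem~\ref{thm:KL} below). Our main technical result, Theorem~\ref{thm:rigid}, says that the dual solution has room to spare in every non-affine direction, uniformly up to the boundary of the cube. The affine directions correspond to shifting and tilting the two hyperplanes, and we deal with them using the integrality of fiber sizes. The argument applies to sets with few Schur triples, so it can be combined with the container method. It needs no computer verification.

\subsection{Notation}

Throughout, $n$ is large in terms of all other parameters. The letters $c$ and $K$ denote small and large positive constants that may change from line to line. These and all implied constants depend only on $d$, unless a subscript indicates otherwise. We write $t_+=\max(t,0)$ and $t_-=\max(-t,0)$.

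For $e\geq2$, the function $f_e$ is Lipschitz, symmetric about $e/2$, and strictly increasing on $[0,e/2]$. The slice $L_{e,N}(r):=\setcond{x\in\{0,\ldots,N\}^e}{\sigma(x)=r}$ satisfies
\begin{equation}\label{eq:layer}
|L_{e,N}(r)|=N^{e-1}f_e(r/N)+O(N^{e-2}).
\end{equation}
The function $f_d(s)-2f_d(2s)$ is negative on $(0,d/3]$ and increasing on $[d/4,d/2]$, and $u$ is its unique root in $(0,d/2)$; see \cite[Section~3]{KL26}. Put
\[v:=d-2u,\qquad \theta:=\frac{u}{u+v}.\]
Thus $0<v<d/3<u<d/2$, $\theta>1/2$ and $f_d(u)=2f_d(v)$. We have $u=4/5$ for $d=2$ and $u=(15-\sqrt{15})/10=1.112\ldots$ for $d=3$.

\section{Joint mixability}

\begin{thm}[{Keevash and Lim~\cite[Theorem~1.5]{KL26}}]\label{thm:KL}
If $r,s,t$ are nonnegative integers with sum $eN$, then there are random vectors, uniform on $L_{e,N}(r)$, $L_{e,N}(s)$ and $L_{e,N}(t)$ respectively, whose sum is always $N\ones$.
\end{thm}

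We need to know that such vectors can be made to visit certain prescribed regions. It is enough to show this in the continuous setting. Let $P(r):=\setcond{x\in[0,1]^d}{\sigma(x)=r}$, and call a point \emph{interior} if it lies in $(0,1)^d$. Fix any ordering $(r_1,r_2,r_3)$ of $(u,u,v)$. A \emph{state} is a triple in $P(r_1)\times P(r_2)\times P(r_3)$ with sum $\ones$. A \emph{coupling} is a probability measure on states with three uniform marginals. Couplings exist, by taking a weak limit in Theorem~\ref{thm:KL}. To $x\in P(r_1)$ we associate the state
\[\omega(x):=\Big(x,\ \frac{r_2}{r_2+r_3}(\ones-x),\ \frac{r_3}{r_2+r_3}(\ones-x)\Big).\]
The \emph{central state} $\omega(r_1\ones/d)$ consists of the centres of the three slices. Say that a measure is \emph{positive near} a point if it dominates a positive multiple of Lebesgue measure, of the appropriate dimension, on a neighbourhood of that point.

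\begin{prop}\label{prop:coupling}
\begin{enumerate}
\item Some coupling is positive near the central state.
\item For each interior $x\in P(r_1)$ and each neighbourhood $U$ of $\omega(x)$, there is a coupling $\mu$ such that the first marginal of $\mu|_U$ is positive near $x$.
\end{enumerate}
\end{prop}

We will modify a given coupling by resampling two coordinates at a time, so we first consider intervals. Let $a_1,a_2,a_3\geq0$ satisfy the triangle inequalities. An \emph{$a$-mixing} is a probability measure on $\setcond{p\in\RR^3}{\sigma(p)=0}$ whose marginals are uniform on the intervals $[-a_l,a_l]$. There is a classical example, essentially the disc solution of the Colonel Blotto game~\cite{GW50}. Take $A_1,A_2,A_3\in\RR^3$ of lengths $a_1,a_2,a_3$ and with sum zero, and let $\xi$ be uniform on the unit sphere. By Archimedes' theorem, the law $\kappa_a$ of $(\xi\cdot A_1,\xi\cdot A_2,\xi\cdot A_3)$ is an $a$-mixing. Its support contains $0$.

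Call $(a,p)$ \emph{admissible} if $\sigma(p)=0$, $|p_l|<a_l$ for all $l$, and one of the following holds:
\begin{enumerate}
\item[(i)] the three triangle inequalities are strict;
\item[(ii)] $a_1=a_2+a_3$ and $p_2/a_2=p_3/a_3$.
\end{enumerate}

\begin{lem}\label{lem:interval}
Let $(a,p)$ be admissible and let $U$ be a neighbourhood of $p$. There are $\eps>0$ and a measurable choice of an $a'$-mixing $\kappa'_{a'}$ for every $a'$, such that whenever $\|a'-a\|<\eps$, the first marginal of $\kappa'_{a'}|_U$ has density at least $\eps$ on $(p_1-\eps,p_1+\eps)$. In case (i), we can moreover ensure that $\kappa'_{a'}$ has density at least $\eps$ on the disc of radius $\eps$ about $p$.
\end{lem}
\begin{proof}
In case (ii), take $\kappa'_{a'}=\kappa_{a'}$. The point $p$ is the image of a unit vector $\xi_0$ that is not parallel to $A_1$. For $a'$ near $a$, we can take the vectors $A_l'$ near $A_l$, with $A_1'$ parallel to $A_1$. A fixed small cap about $\xi_0$ is then mapped into $U$, and it supplies the required density.

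In case (i), the measure $\kappa_a$ lives on an open ellipse $E$ centred at $0$, whose coordinate projections are the intervals $(-a_l,a_l)$. On any compact subset of $E$, the density of $\kappa_{a'}$ is bounded below uniformly for $a'$ near $a$. Consider the signed measure
\[\delta_{z+(h,-h,0)}+\delta_{z+(-h,0,h)}-\delta_z-\delta_{z+(0,-h,h)}.\]
Its first marginal is the second difference $\delta_{z_1+h}-2\delta_{z_1}+\delta_{z_1-h}$, and its other marginals vanish. There are analogous measures for the other two coordinates. For a positive integer $j$, the $l$th marginal of $\delta_p-j\delta_{p/j}+(j-1)\delta_0$ is a combination of second differences with step $p_l/j$, centred between $0$ and $p_l$. If $j$ is large, we can cancel all of these by measures of the above kind supported in $E$.

We obtain a signed measure with zero marginals, equal to $\delta_p$ plus a measure with finite support in $E$. Convolve it with the uniform measure on a small disc, and add a small positive multiple of the result to $\kappa_{a'}$ for all $a'$ near $a$. For other $a'$, leave $\kappa_{a'}$ unchanged.
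\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coupling}]
Given a state $(x,y,z)$ and coordinates $i\neq j$, put
\[R=(x_i+x_j,\ y_i+y_j,\ z_i+z_j),\qquad p=\tfrac12(x_i-x_j,\ y_i-y_j,\ z_i-z_j),\]
and $a_l=\frac12\min(R_l,2-R_l)$. We have $\sigma(R)=2$. So $a$ satisfies the triangle inequalities strictly if all $R_l<1$, while if $R_l\geq1$ then $a_l$ is the sum of the other two entries. An \emph{$\{i,j\}$-step} resamples $p$ from an $a$-mixing, keeping $R$ and all other coordinates fixed. This resamples each of $x,y,z$ uniformly along a chord of its slice in direction $e_i-e_j$. Hence steps take couplings to couplings.

We first check that at the state $\omega(x)$, with $x$ interior, the pair $(a,p)$ is admissible whenever $x_i+x_j\geq r_1/d$. If $R_1\geq1$, then (ii) holds. Otherwise we need $R_2,R_3<1$. This is clear if $d=2$, and also if $r_1=v$, since then $R_2=R_3=1-R_1/2$. In the remaining case, Lemma~\ref{lem:u} below gives $\rho:=u/d<3/8$, so
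\[R_2,R_3\leq\frac{\rho(2-\rho)}{1-\rho}<1.\]

Let $\cS$ be the set of states each of whose neighbourhoods has positive mass under some coupling. It is compact and non-empty. Since $0$ lies in the support of every $\kappa_a$, the set $\cS$ is closed under averaging coordinates $i$ and $j$ in all three vectors. So an element of $\cS$ of least Euclidean norm must be the central state.

Next, suppose that $x$ is interior and $\omega(x)\in\cS$. We prove (2) for this $x$. By symmetry assume that $x_d$ is a largest coordinate, so that $\omega(x)$ is admissible for every pair $\{i,d\}$. Set $U_{d-1}=U$. For $i=d-1,\ldots,1$ in turn, Lemma~\ref{lem:interval} gives a neighbourhood $U_{i-1}$ of $\omega(x)$ and an $\{i,d\}$-step with the following property. Start anywhere in $U_{i-1}$ and restrict to the event of landing in $U_i$. Then the new $i$th coordinate of the first vector has density uniformly bounded below on a fixed interval about $x_i$. Now take a coupling that gives $U_0$ positive mass, and apply the steps in the order $i=1,\ldots,d-1$. Coordinate $i$ is not changed after step $i$, so the density bounds multiply, and (2) follows. At the central state all pairs are of type (i), and the same argument with discs in place of intervals gives (1).

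It remains to show that $\omega(x)\in\cS$ for every interior $x$. By (1), this holds for $x$ near the centre. Let $x'$ be obtained from $x$ by averaging a largest and a smallest coordinate, say $i$ and $j$. Then $\omega(x)$ and $\omega(x')$ differ only in these coordinates, and $\omega(x)$ is admissible for $\{i,j\}$. By Lemma~\ref{lem:interval}, $\omega(x')\in\cS$ implies $\omega(x)\in\cS$. Passing from $x$ to $x'$ multiplies the squared distance to the centre by at most $1-1/(2d)$, so finitely many iterations complete the proof.
\end{proof}

\section{Slice estimates}

For $e\geq3$ and $0<s<e$, one coordinate of a uniform point of $\setcond{x\in[0,1]^e}{\sigma(x)=s}$ has density $q(t)=f_{e-1}(s-t)/f_e(s)$ on $[0,1]$ and mean $s/e$. Write $q_0(e,s)=q(0)$ and $q_1(e,s)=q(1)$. The standard B-spline identities for $f_e$ read
\begin{equation}\label{eq:spline}
f_e'(s)/f_e(s)=q_0-q_1,\qquad sq_0+(e-s)q_1=e-1.
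\end{equation}

\begin{lem}\label{lem:q}
If $s\leq e/2$, then $q_0\geq(e-1)/e$. If $s\leq(e-1)/2$, or if $(e,s)=(3,u_3^*)$, then
\[q_0>\frac{e-1}{e}\cdot\frac{e-s}{s},\qquad q_1<\frac{e-1}{e}\cdot\frac{s}{e-s}.\]
\end{lem}
\begin{proof}
The first statement follows from \eqref{eq:spline} and $q_0\geq q_1$. By \eqref{eq:spline}, the other two inequalities are both equivalent to $s^2q_0>(e-s)^2q_1$. If $s\leq(e-1)/2$, then $q$ is continuous, non-increasing and non-constant. With $\rho=s/e$, this gives
\[\frac{\rho^2}{2}q_0>\int_0^\rho(\rho-t)q(t)\,dt=\int_\rho^1(t-\rho)q(t)\,dt\geq\frac{(1-\rho)^2}{2}q_1.\]
For $(e,s)=(3,u_3^*)$ we have $s^2(2-s)>1>(3-s)^2(s-1)$.
\end{proof}

\begin{lem}\label{lem:u}
For $d\geq3$ we have $u<d/3+1/6$ and $u<3d/8$.
\end{lem}
\begin{proof}
For $d=3$ we know the value of $u$. For $d\geq4$ the first bound implies the second, and it is equivalent to $f_d(d/3+1/6)>2f_d(d/3-1/3)$. For $d=4$ this says $23/48>1/3$. For $d=5$ it follows from $24f_5(s)=s^4-5(s-1)^4$ on $[1,2]$, which gives $24f_5(11/6)>8$ and $24f_5(4/3)<4$. Let $d\geq6$. By \eqref{eq:spline} and Lemma~\ref{lem:q},
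\[\frac{f_d'(s)}{f_d(s)}>(d-1)\Big(\frac1s-\frac1{d-s}\Big)\qquad\text{for }0<s\leq\frac{d-1}{2}.\]
Integrating, we get
\[\frac{f_d(d/3+1/6)}{f_d(d/3-1/3)}>\Big(1+\frac{3}{4(d-1)}\Big)^{d-1}\geq\Big(\frac{23}{20}\Big)^5>2.\qedhere\]
\end{proof}

The next lemma plays the role of \cite[Lemma~3.1]{KL26}, which concerns faces of codimension one. We need it for every codimension $k$.

\begin{lem}\label{lem:slice}
Let $1\leq k\leq u$ be an integer and put $e=d-k$. Then $e\geq2$ and
\begin{enumerate}
\item $(1-\theta)^{-k}f_e(u-k)<f_e(v)$,
\item $\theta^{-k}f_e(u-k)+2^{k+1}f_e(v-k)<f_e(u)$.
\end{enumerate}
\end{lem}
\begin{proof}
We have $d\geq3$ and $e\geq d-u>u\geq1$. For $r,s\in\{u,v\}$, put
\[\Pi(r,s):=\Big(\frac{d-r}{s}\Big)^k\frac{f_e(r-k)/f_d(r)}{f_e(s)/f_d(s)}.\]
We claim that $\Pi(r,s)<r/(d-s)$. This is trivial if $k\geq r$. Otherwise
\[\Pi(r,s)=\prod_{j=0}^{k-1}\frac{d-r}{s}\cdot\frac{q_1(d-j,r-j)}{q_0(d-j,s)}.\]
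Lemma~\ref{lem:u} gives $u-v<1/2$, and $u\leq(d-1)/2$ if $d\geq4$. So by Lemma~\ref{lem:q}, the factor with $j=0$ is less than $r/(d-s)$. For $j\geq1$ we have $r-j\leq(d-j-1)/2$. We also have $s\leq(d-j)/2$, because $j\leq u-1<v$. By Lemma~\ref{lem:q}, the $j$th factor is at most $(r-j)/s\leq1$. This proves the claim.

Since $f_d(u)=2f_d(v)$, the ratio of the two sides of (1) is $2\Pi(u,v)<2u/(d-v)=1$. For (2), the ratio is $\Pi(u,u)+\Pi(v,u)<(u+v)/(d-u)=1$.
\end{proof}

\section{Weights for the dual program}\label{sec:weights}

Let $m$ be an integer with $|m-un|\leq n^{2/3}$; all estimates are uniform in $m$. Put
\[N:=n-2\iota,\qquad r^-:=m-\iota d,\qquad r^+:=dn-2m+1,\qquad b:=(N,\ldots,N,N+1),\]
so that $2r^-+r^+=\sigma(b)$. The fibers of $Q^\pm$ will be indexed by
\[H^\pm:=\setcond{x\in\{0,\ldots,N\}^{d-1}\times\ZZ}{\sigma(x)=r^\pm}.\]
Let $H:=H^-\cup H^+$ and $\Omega:=\setcond{(x,y,z)\in H^-\times H^-\times H^+}{x+y+z=b}$. For $x\in H$, define
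\[\partial(x):=\frac1n\min_i\min(x_i,b_i-x_i),\qquad
\chi(x):=\begin{cases}1&\text{if }0<x_d<N+1,\\ 1/2&\text{if }x_d\in\{0,N+1\},\\ 0&\text{otherwise.}\end{cases}\]
For $\phi:H\to\RR$, write $\Delta\phi(x,y,z):=\phi(x)+\phi(y)+\phi(z)$ and
\[\Sigma(\phi):=\sum_H\chi\phi,\qquad\|\phi\|:=\sum_H\chi|\phi|,\qquad V(\phi):=\frac1n\sum_\Omega(\Delta\phi)_-.\]
The constraints of our linear program are $\Delta\phi\geq0$, and $V(\phi)$ measures how badly they fail. Let $\cN$ be the space of functions given on $H^\pm$ by
\[\ell(x)=\beta\cdot x+\gamma^\pm,\qquad\text{where }\beta\cdot b+2\gamma^-+\gamma^+=0.\]
These satisfy $\Delta\ell=0$ on $\Omega$. The aim of this section is the following inequality, which has no additive error depending on $n$ alone.

\begin{thm}\label{thm:rigid}
For every $\phi:H\to\RR$ there is $\ell\in\cN$ such that
\[c\|\phi-\ell\|\leq\Sigma(\phi-\ell)+KV(\phi).\]
\end{thm}

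We use two systems of weights on $\Omega$, one for the boundary and one for the interior.

\subsection{Weights near the boundary}

\begin{lem}\label{lem:split}
Let $0<\vartheta<1$. Each integer $t\geq0$ has a random splitting $t=t'+t''$ into nonnegative integers, with $|t'-\vartheta t|\leq1$, such that
\[\sum_{t\geq1}\PP(t'=j)=\frac1\vartheta\quad\text{for }j\geq1,\qquad\frac12+\sum_{t\geq1}\PP(t'=0)=\frac1{2\vartheta},\]
and likewise for $t''$ with $1-\vartheta$ in place of $\vartheta$. In particular, $\sum_{t\geq0}\PP(t'=j)\leq1/\vartheta$ for all $j$.
\end{lem}
\begin{proof}
Let $\alpha,\alpha'$ be independent and uniform on $(0,1)$. For all integers $i\geq0$, place a red point at $(i+\alpha)/\vartheta$ and a blue point at $(i+\alpha')/(1-\vartheta)$. Let $t'$ count the red points among the first $t$ points. The expected number of blue points is $(1-\vartheta)/\vartheta$ between two consecutive red points, and half of this before the first red point. The formulas follow.
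\end{proof}

We split a negative integer by splitting its absolute value and changing signs. Put $h^-:=\theta(u-1)$ and $h^+:=(1-\theta)(u-1)$.

\begin{lem}\label{lem:boundary}
There is $c_0\in(0,1)$ such that for every sufficiently small $\eta>0$ there is $\eta'>0$ with the following property. Each $x\in H$ with $x_d\geq0$ can be completed by two random \emph{partners} to a triple in $\Omega$, with every outcome having probability $O_\eta(1/n)$, so that the expected number $p(x,y)$ of partners equal to $y$ satisfies the following.
\begin{enumerate}
\item We have $p=p_0+p_1$ with $p_0,p_1\geq0$. Here $p_0(x,y)=O_\eta(n^{1-d})$, and $p_0(x,y)=0$ unless $\partial(y)\geq\eta'$. Also $p_1(x,y)=0$ unless $\partial(y)\leq\eta$, and
\[\sum_x\chi(x)p_1(x,y)\leq(1-c_0)\chi(y).\]
\item For $y\in H^\pm$, we have
\[\Lambda(y):=\sum_{x:\,x_d\geq N+1}(1-\chi(x))p(x,y)\leq(1-c_0)(1-\chi(y)).\]
Moreover, $\Lambda(y)=0$ unless $0\leq-y_d\leq h^\pm n+O(n^{2/3})$, and $\Lambda(y)=o(1)$ if $-y_d\geq h^\pm n-n^{3/4}$.
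\end{enumerate}
\end{lem}
\begin{proof}
Let $j_0$ be a large constant. Choose $L$ uniformly from the $j_0$ scales $4\floor{10^{-j}\eta n}$, $1\leq j\leq j_0$. Given $x$, put
\[t=b-x,\qquad I=\setcond{i}{t_i<L},\qquad J=\{1,\ldots,d\}\setminus I,\qquad k=|I|,\qquad e=|J|.\]
The coordinates of $x$ are nonnegative and $\eta$ is small, so $k\leq u$. Hence $e\geq2$.

\medskip\noindent\underline{Construction of the partners $y,z$}.
If $x\in H^-$, we seek $y\in H^-$ and $z\in H^+$, and set $\vartheta=\theta$. If $x\in H^+$, we seek $y,z\in H^-$, and set $\vartheta=1/2$. For $i\in I$, split $t_i=y_i+z_i$ independently by Lemma~\ref{lem:split}.

Put $N'=N+1-L$, so that $x_J\in\{0,\ldots,N'\}^J$. Let $\xi$ be uniform among the vectors in $\ZZ^J$ with sum zero and entries of size at most $L/4$, independently of all other choices. For $j\in J$, set
\[y_j=\tilde y_j+L/2+\xi_j,\qquad z_j=\tilde z_j+(b_j-N'-L/2)-\xi_j,\]
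where $\tilde y,\tilde z$ are chosen as follows. The required values of $\sigma(y)$ and $\sigma(z)$ determine $\sigma(\tilde y)$ and $\sigma(\tilde z)$. These are positive integers, and together with $\sigma(x_J)$ they add up to $eN'$. Fix random vectors as in Theorem~\ref{thm:KL} for these three sums, and sample $(\tilde y,\tilde z)$ conditionally on the first vector being $x_J$.

Then $x+y+z=b$, and $L/5\leq y_j,z_j\leq b_j-L/5$ for $j\in J$. Owing to $\xi$, each outcome has probability $O(L^{1-e})$. Let $p_0$ be the contribution to $p$ from $I=\emptyset$, and $p_1$ the remainder. The statements about $p_0$ and the support of $p_1$ follow.

\medskip\noindent\underline{Bounding the two sums}.
From now on, $y$ denotes either partner and $\vartheta\in\{\theta,1-\theta,1/2\}$ denotes its share of the splitting. Let $r=u$ or $v$ according as $x\in H^-$ or $H^+$, and define $s$ in the same way for $y$. The sum in (1) vanishes unless $0\leq y_d\leq N$, and the sum in (2) vanishes unless $y_d\leq0$. In these ranges both required bounds equal $(1-c_0)\zeta$, where $\zeta=1/2$ if $y_d=0$ and $\zeta=1$ otherwise.

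Fix $y$, $L$, $I\neq\emptyset$, $r$, and which of the two partners is to equal $y$. Put $h=(x_d-N-1)_+/n$ and $h'=(y_d)_-/n$, so that $h'=\vartheta h+O(1/n)$. Then
\[\sigma(x_J)/N'=r-k-h+O(\eta),\qquad\sigma(\tilde y)/N'=s+h'+O(\eta).\]
In particular, there is no contribution unless $h'\leq\vartheta(r-k)+O(\eta)$. Given $x_I$ and $y_I$, the probabilities of obtaining $y_J$, summed over $x_J$, total at most
\begin{equation}\label{eq:ratio}
|L_{e,N'}(\sigma(x_J))|\big/|L_{e,N'}(\sigma(\tilde y))|,
\end{equation}
since the marginals in Theorem~\ref{thm:KL} are uniform. By Lemma~\ref{lem:split}, the weighted sum over $x_I$ of the probabilities of obtaining $y_I$ is at most $\zeta\vartheta^{-k}$. Here we use that $t_d=0$ has weight $1/2$ in both (1) and (2). As $r-k\leq e/2$, we see from \eqref{eq:layer} that the contribution is at most
\[\zeta\,\vartheta^{-k}\,\frac{f_e(r-k)+O(\eta)}{f_e(s+h')-O(\eta)}.\]
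We add these contributions for fixed $L$ and $I$, in three cases.
\begin{itemize}
\item Suppose that $y\in H^+$. Then $r=u$, $\vartheta=1-\theta$ and $v+h'\leq v+(u-k)/2+O(\eta)\leq e/2+O(\eta)$. So $f_e(v+h')\geq f_e(v)-O(\eta)$, and Lemma~\ref{lem:slice}(1) applies.
\item Suppose that $y\in H^-$, and that either $u+h'\leq e/2$ or some $x\in H^+$ contributes. As $u+(v-k)/2=e/2$, in both situations $u+h'\leq e/2+O(\eta)$. So $f_e(u+h')\geq f_e(u)-O(\eta)$. There is one term with $(r,\vartheta)=(u,\theta)$ and there are two with $(r,\vartheta)=(v,1/2)$, so Lemma~\ref{lem:slice}(2) applies.
\item Otherwise only $(r,\vartheta)=(u,\theta)$ contributes, and $e/2<u+h'\leq e-v+O(\eta)$. So $f_e(u+h')\geq f_e(v)-O(\eta)$, and Lemma~\ref{lem:slice}(1) applies because $\theta>1-\theta$.
\end{itemize}
Thus the total for fixed $L$ and $I$ is at most $(1-2c_0)\zeta$, for some $c_0=c_0(d)>0$ and all small $\eta$.

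If no coordinate of $y$ lies in $[L/5,L]$, then only $I=\setcond{i}{y_i<L}$ can contribute. This covers all but at most $d$ scales, and at those scales there are at most $2^d$ choices of $I$. Averaging over $L$ gives at most $(1-2c_0+d2^d/j_0)\zeta\leq(1-c_0)\zeta$.

Finally, suppose that $x_d\geq N+1$, which forces $d\geq3$. Then $h\leq r-1+O(n^{-1/3})$. Since $(v-1)/2<h^-$, this gives the stated support of $\Lambda$. If $-y_d\geq h^\pm n-n^{3/4}$, then only points $x\in H^-$ with $x_1+\cdots+x_{d-1}=o(n)$ contribute, and for these \eqref{eq:ratio} is $o(1)$.
\end{proof}

For any triple in $\Omega$, the negative part of $\phi$ at one entry is at most $(\Delta\phi)_-$ plus the positive parts at the other two entries. So Lemma~\ref{lem:boundary}(1) gives, for all $X\subseteq H$,
\begin{equation}\label{eq:boundary}
\sum_X\chi\phi_-\leq(1-c_0)\sum_{\partial\leq\eta}\chi\phi_++O_\eta\Big(n^{1-d}\sum_X\chi\Big)\sum_{\partial\geq\eta'}\phi_++O_\eta(V(\phi)).
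\end{equation}

\subsection{Weights in the interior}

We need a local $L^1$ linearity test. Its proof combines the arguments of Blum, Luby and Rubinfeld~\cite{BLR} and of Hyers~\cite{H41}. Let $B_k=\{-k,\ldots,k\}^{d-1}$.

\begin{lem}\label{lem:BLR}
Let $k\geq1$, and let $g,g'$ be real functions with $\EE_{x,y\in B_{8k}}|g(x)+g(y)+g'(x+y)|=\delta$. Then there are $\beta\in\RR^{d-1}$ and $\gamma\in\RR$ such that
\[\EE_{x\in B_k}|g(x)-\beta\cdot x-\gamma|+\EE_{z\in B_k}|g'(z)+\beta\cdot z+2\gamma|=O(\delta).\]
\end{lem}
\begin{proof}
For $x\in B_{4k}$, let $F(x)=\EE_{y\in B_{4k}}[g(x+y)-g(y)]$. The pairs $(x+y,y')$ and $(y,x+y')$ have equal sums. Comparing them and averaging over $y,y'\in B_{4k}$, we get
\begin{equation}\label{eq:BLR}
\EE_{y\in B_{4k}}|g(x+y)-g(y)-F(x)|=O(\delta)\qquad\text{for every }x\in B_{4k}.
\end{equation}
Three applications of this, restricted to $y\in B_{2k}$ and a translate of it, give $F(x+x')=F(x)+F(x')+O(\delta)$ for all $x,x'\in B_{2k}$.

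Choose $\beta$ so that $F_0(x)=F(x)-\beta\cdot x$ vanishes at each $2ke_i$. Fix $i$ and let $a=\max_{0\leq j\leq2k}|F_0(je_i)|$. Since $F_0(je_i)+F_0((2k-j)e_i)=O(\delta)$, some $j\leq k$ has $|F_0(je_i)|\geq a-O(\delta)$. Then $a\geq|F_0(2je_i)|\geq2a-O(\delta)$, so $a=O(\delta)$. By approximate additivity, $F_0=O(\delta)$ on all of $B_{2k}$.

By \eqref{eq:BLR}, some $y\in B_k$ now has $\EE_{x\in B_{2k}}|g(x+y)-g(y)-\beta\cdot x|=O(\delta)$. This gives the bound for $g$. The bound for $g'$ follows, as each $z\in B_k$ is a sum of two elements of $B_k$ in at least $k^{d-1}$ ways.
\end{proof}

For weights $w:\Omega\to[0,\infty)$, let $W(x)$ be the total weight of the triples containing $x$, counted with multiplicity. Thus $\sum_\Omega w\Delta\phi=\sum_HW\phi$.

\begin{lem}\label{lem:interior}
For each $\eta>0$ there is $K_\eta$ such that, for all sufficiently small $\eps>0$, there are weights $w=O_\eps(1/n)$ with the following properties.
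\begin{enumerate}
\item $W\leq1+o(1)$ everywhere, $W=1+o(1)$ where $\partial\geq2\eps$, and $W=0$ where $\partial<\eps^2$.
\item For every $\phi$ there is $\ell\in\cN$, independent of $\eps$, with $\sum_{\partial\geq\eta}|\phi-\ell|\leq K_\eta\sum_\Omega w|\Delta\phi|$.
\end{enumerate}
\end{lem}
\begin{proof}
We parametrize all slices by their first $d-1$ coordinates, so that $P(r)$ has volume $f_d(r)$. Given a coupling $\mu$ for $(u,u,v)$, form a random element of $\Omega$ as follows. Sample a state, contract it towards the central state by the factor $1-\eps$, and multiply by $N$. Round down the first $d-1$ coordinates of the first two vectors, and add to these vectors independent uniform elements of $B_{\floor{\eps^2n}}$. This specifies $x,y\in H^-$, and we put $z=b-x-y$. Let $w_{\mu,\eps}$ be the law of $(x,y,z)$ multiplied by $f_d(v)((1-\eps)n)^{d-1}$.

The added noise gives $w_{\mu,\eps}=O_\eps(n^{1-d})$. The contracted slices are at distance at least $c\eps$ from the boundary of the cube, and they contain all points of the original slices at distance at least $\eps$ from it. The rounding changes the probability of any box of side $\Theta(\eps^2n)$ by $o(1)$. Since $\mu$ has uniform marginals and $f_d(u)=2f_d(v)$, property (1) holds for every $\mu$.

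The construction is linear and monotone in $\mu$, and before scaling it moves points by $O(\eps)$. So a lower bound for the density of $\mu$, or of a marginal of $\mu|_U$, on a neighbourhood gives a corresponding lower bound at all lattice points of a smaller neighbourhood. The constants in these bounds do not depend on $\eps$, once $\eps$ is small.

Given $\phi$, apply Lemma~\ref{lem:BLR} to $\phi$ on a small central box of $H^-$ of side $\Theta(n)$, with $g'(x+y)=\phi(b-x-y)$. This produces $\ell\in\cN$. Call an interior point of $P(u)$ or $P(v)$ \emph{good} if there are a neighbourhood $U\subset\RR^d$ of it, a coupling $\mu$ and a constant $K'$ such that
\[\sum_{H\cap nU}|\phi-\ell|\leq K'\sum_\Omega w_{\mu,\eps}|\Delta\phi|\]
for all small $\eps$, all large $n$ and all $\phi$. By averaging, one coupling serves for any finite set of good points. By Proposition~\ref{prop:coupling}(1) and Lemma~\ref{lem:BLR}, all points near the two centres are good, provided that the central box was chosen small enough.

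Let $x^*$ be interior, and suppose that the other two entries of $\omega(x^*)$ are good. Apply Proposition~\ref{prop:coupling}(2) with a small neighbourhood $U$ of $\omega(x^*)$, reordering the entries if $x^*\in P(v)$. The part of $w_{\mu,\eps}$ coming from $\mu|_U$ has degrees bounded below near $nx^*$ and at most $2$ everywhere. Sum the inequality
\[|(\phi-\ell)(x)|\leq|\Delta\phi|+|(\phi-\ell)(y)|+|(\phi-\ell)(z)|\]
against these weights, where $x$ is the entry near $nx^*$. This shows that $x^*$ is good. The other two entries of $\omega(x^*)$ are interior, and their distances from the centres of their slices are at most $\theta$ times that of $x^*$. Since $\theta<1$, induction shows that all interior points are good. Property (2) follows by compactness.
\end{proof}

\subsection{Combining the weights}

\begin{proof}[Proof of Theorem~\ref{thm:rigid}]
Fix $\eta_0$ small enough for Lemma~\ref{lem:boundary}, and apply Lemma~\ref{lem:interior} with $\eta_0'$ in place of $\eta$. Replace $\phi$ by $\phi-\ell$, which does not change $\Delta\phi$. For the weights with parameter $\eps$, write $Z_\eps=\sum w|\Delta\phi|$. By \eqref{eq:boundary} with $X=H$ and $\eta=\eta_0$, we have $c_0\sum\chi\phi_+\leq\Sigma(\phi)+KZ_\eps+KV(\phi)$. Since $\|\phi\|=2\sum\chi\phi_+-\Sigma(\phi)$, this gives
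\begin{equation}\label{eq:first}
\|\phi\|\leq(2/c_0-1)\Sigma(\phi)+K_1Z_\eps+K_1V(\phi),
\end{equation}
with $K_1$ independent of $\eps$.

On the other hand, $Z_\eps\leq\sum W\phi+O_\eps(V(\phi))$, and Lemma~\ref{lem:interior}(1) gives
\[\sum W\phi\leq\Sigma(\phi)+\sum_{\partial<2\eps}\chi\phi_--\sum_{\partial<\eps^2}\chi\phi_++o(\|\phi\|).\]
Apply \eqref{eq:boundary} with $X=\{\partial<2\eps\}$, for which $\sum_X\chi=O(\eps n^{d-1})$. For any small $\eta>\eps$ we obtain
\begin{equation}\label{eq:second}
Z_\eps\leq\Sigma(\phi)+\sum_{\eps^2\leq\partial\leq\eta}\chi\phi_++\big(O_\eta(\eps)+o(1)\big)\|\phi\|+O_{\eps,\eta}(V(\phi)).
\end{equation}

Fix an integer $j_1\geq6K_1$. Choose constants $\eta_1\gg\eps_1\gg\eta_2\gg\cdots\gg\eps_{j_1}$ so that the intervals $[\eps_j^2,\eta_j]$ are disjoint and each term $O_{\eta_j}(\eps_j)$ in \eqref{eq:second} is at most $1/j_1$. For some $j$, the sum in \eqref{eq:second} is at most $\|\phi\|/j_1$. Then $Z_{\eps_j}\leq\Sigma(\phi)+3\|\phi\|/j_1+KV(\phi)$, and \eqref{eq:first} gives
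\[\tfrac12\|\phi\|\leq(2/c_0-1+K_1)\Sigma(\phi)+KV(\phi).\qedhere\]
\end{proof}

\section{Stability and the exact result}

For $\lambda\in\RR^d$ and $\nu\in\RR$, define the \emph{slab}
\[T(\lambda,\nu):=Q\setminus\Big(\setcond{p\in Q^-}{\lambda\cdot p<\nu}\cup\setcond{p\in Q^+}{\lambda\cdot p\geq2\nu}\Big),\]
which is sum-free. Its \emph{tilt} is $\tau=\|\lambda-\ones\|_\infty+|\nu/n-u|$. We only consider slabs with $\tau\leq\tau_0$, where $\tau_0=\tau_0(d)>0$ is a sufficiently small constant. A slab is \emph{straight} if $\lambda=\ones$ and $\nu\in\ZZ$, in which case it is $T_\nu$. Let $\Sch(C)$ be the number of ordered Schur triples in $C$. All of our main theorems rest on the following statement.

\begin{thm}\label{thm:robust}
Let $C\subseteq Q$ be any set, and put $E=\Sch(C)/n$. Then at least one of the following holds.
\begin{enumerate}
\item Some straight slab $T$ satisfies $c|C\triangle T|\leq M-|C|+KE$.
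\item Some slab $T$, of tilt $\tau$, satisfies $c\big(|C\triangle T|+\tau^2n^d+n^{d-1}\big)\leq M-|C|+KE$.
\end{enumerate}
\end{thm}

We first refine the fiber inequality of Lepsveridze and Sun~\cite[Lemma~2.3]{LS23}. For $X\subseteq\{0,\ldots,N\}$, let $\psi(X)=N+1-|X|$ and $g(X)=|X\triangle\{\psi(X),\ldots,N\}|$. So $g(X)$ is the distance from $X$ to the final segment of the same size.

\begin{lem}\label{lem:fiber}
Let $X_1,X_2,X_3\subseteq\{0,\ldots,N\}$, and suppose that $j_1+j_2+j_3=N$ has $s$ solutions with $j_l\in X_l$. Then
\[\sum_l\Big(\psi(X_l)-\frac16g(X_l)\Big)\geq N+1-2s.\]
\end{lem}
\begin{proof}
Deleting an element changes $\psi$ by $1$ and $g$ by at most $2$, so we may assume that $s=0$. If $X_1\neq\emptyset$, let $a=\min X_1$. Each of the $N+1-a$ solutions of $j_2+j_3=N-a$ has $j_2\notin X_2$ or $j_3\notin X_3$. Hence
\[\sum_l\psi(X_l)-(N+1)\geq\psi(X_1)-a\geq g(X_1)/2.\]
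The outer inequality is trivial if $X_1=\emptyset$. Now average it over the three sets.
\end{proof}

For $d=2$ we use two known results. The first is Green's removal lemma~\cite{G05}: a subset of $Q$ with $o(n^{2d})$ Schur triples can be made sum-free by deleting $o(n^d)$ points. The second is \cite[Theorem~1.2]{LWWY}: for each $\gamma>0$ there is $\delta>0$ such that, for large $n$, every sum-free subset of $\{1,\ldots,n\}^2$ of size more than $(3/5-\delta)n^2$ lies in $\setcond{p}{(4/5-\gamma)n\leq\sigma(p)<(8/5+\gamma)n}$.

Define the \emph{image} of $p\in Q^-$ to be $p-\iota\ones$, and that of $p\in Q^+$ to be $n\ones-p$. Both maps are bijections onto $\{0,\ldots,N\}^d$. A triple in $Q^-\times Q^-\times Q^+$ is a Schur triple exactly when its images sum to $N\ones$.

\begin{proof}[Proof of Theorem~\ref{thm:robust}]
Conclusion (2) is trivial whenever its right-hand side is at least a positive constant times $n^d$. So we may assume that $E=O(n^d)$ and $|C|\geq M-\delta n^d$, for a small constant $\delta$.

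\medskip\noindent\underline{A reduction for $d=2$}.
By the two results just quoted, $|C\triangle T_{\floor{un}}|/n^2$ is as small as we wish. A point $p$ with $\sigma(p)<0.7n$ or $\sigma(p)>1.7n$ forms at least $cn^2$ Schur triples with two points of $T_{\floor{un}}$. Indeed, in the first case we can add to $p$ any $q\in Q$ with $p+q\in Q$ and $0.81n\leq\sigma(q)\leq0.89n$. In the second, we can write $p$ as a sum of two points near $p/2$. Most of these pairs lie in $C$, so $C$ contains only $O(\Sch(C)/n^2)$ such points $p$. Deleting them affects only the constant $K$. Thus for $d=2$ we may assume that
\begin{equation}\label{eq:strip}
0.7n\leq\sigma(p)\leq1.7n\qquad\text{for all }p\in C.
\end{equation}

\medskip\noindent\underline{Fibers}.
Take any $m$ as in Section~\ref{sec:weights}. For $x\in H^\pm$, the \emph{line} of $x$ consists of the points of $Q^\pm$ whose images agree with $x$ in the first $d-1$ coordinates. The \emph{height} of such a point is the last coordinate of its image. The part of $Q^\pm$ removed in the definition of $T_m$ meets this line in exactly the points of height less than $x_d$.

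For $d\geq3$, the \emph{fiber} $F_x$ is the whole line. For $d=2$, it is the part of the line with $\sigma(p)<1.2n$ if $x\in H^-$, and the part with $\sigma(p)\geq1.2n$ if $x\in H^+$. Let $C_x$ be the set of heights of those points of the line that are not in $F_x\setminus C$. Put
\[\psi(x)=\psi(C_x)=|F_x\setminus C|,\qquad g(x)=g(C_x),\qquad\phi(x)=\psi(x)-x_d.\]
For $\omega=(x,y,z)\in\Omega$, let $s_\omega$ be the number of triples in $C_x\times C_y\times C_z$ with sum $N$. These correspond to distinct Schur triples of $C$. For $d=2$, this is because \eqref{eq:strip} forces $\sigma\leq n$ at both summands and $\sigma\geq1.4n$ at their sum. Since $x_d+y_d+z_d=N+1$, Lemma~\ref{lem:fiber} gives
\begin{equation}\label{eq:constraint}
\Delta(\phi-g/6)(\omega)\geq-2s_\omega,\qquad\sum_{\omega\in\Omega}s_\omega\leq nE.
\end{equation}

Two distinct fibers $F_y,F_z$ can meet only if $d\geq3$, one of $y,z$ is in $H^-$ and the other in $H^+$, and
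\begin{equation}\label{eq:overlap}
-y_d-z_d=m-n+O(1)=(h^-+h^+)n+O(n^{2/3}).
\end{equation}
For $d\geq3$, fix $h_0$ with $h^-<h_0<u-1$, and call $x$ \emph{relevant} if $x_d\geq-h_0n$. For $d=2$, call every $x$ relevant. By \eqref{eq:overlap}, a relevant fiber meets no other fiber $F_y$ with $y_d\geq0$. So for relevant $x$, the set $F_x\setminus T_m$ consists of exactly the points of height less than $x_d$. Also, the weight $\bar\chi(p):=\sum_{y:\,p\in F_y}\chi(y)\in[0,1]$ equals $\chi(x)$ on $F_x$. Setting
\[A=\sum_{p\in C\setminus T_m}(1-\bar\chi(p)),\qquad B=\sum_{p\in T_m\setminus C}(1-\bar\chi(p)),\]
we therefore have
\begin{equation}\label{eq:decomp}
|T_m|-|C|=\Sigma(\phi)+B-A,\qquad|C\triangle T_m|\leq\|\phi\|+\|g\|+A+B.
\end{equation}

\medskip\noindent\underline{Applying the weights}.
We have $A=\sum_{x_d\geq N+1}(1-\chi(x))|C_x|$. If $y,z$ are partners of $x$, then $|C_x|\leq\psi(y)+\psi(z)+2s_\omega$ by Lemma~\ref{lem:fiber}. So Lemma~\ref{lem:boundary}(2), with a fixed $\eta$, gives
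\[A\leq\sum_y\Lambda(y)|F_y\setminus C|+KE\leq(1-c_0)B+KE.\]
For the last step, note that fibers with $\Lambda>0$ are relevant and lie in $T_m$. If $p$ lies in two of them, then by \eqref{eq:overlap} both values of $\Lambda$ are $o(1)$, and $\bar\chi(p)=0$. It follows that $c(A+B)\leq B-A+KE$.

Apply Theorem~\ref{thm:rigid} to $\phi-g/6$, for which $V\leq2E$ by \eqref{eq:constraint}. Together with \eqref{eq:decomp}, this gives $\ell\in\cN$ such that
\begin{equation}\label{eq:master}
cD\leq|T_m|-|C|+KE+|\Sigma(\ell)|,\qquad\text{where }D:=\|\phi-\ell\|+\|g\|+A+B+E.
\end{equation}

Let $k=\max_{\chi>0}|\ell|$. The vector $\beta$ defining $\ell$ matters only modulo $\ones$. After making any one of its coordinates zero, we have $\beta=O(k/n)$ and $\gamma^\pm=O(k)$. We will use the elementary fact that an affine function on a large lattice cube has absolute value at least $c$ times its maximum on three quarters of the cube. As $\beta$ and $\gamma^-$ determine $\gamma^+$, it follows that $|\ell|\geq ck$ on three quarters of any box of side $\Theta(n)$ in $H^-$.

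The $\chi$-weighted sizes of $H^-$ and $H^+$ are $2f_d(v)n^{d-1}$ and $f_d(v)n^{d-1}$, and their weighted centroids are $un\ones/d$ and $vn\ones/d$, all up to relative error $O((|m-un|+1)/n)$. The main terms of $\Sigma(\ell)$ cancel by the definition of $\cN$, leaving
\begin{equation}\label{eq:imbalance}
|\Sigma(\ell)|\leq K(|m-un|+1)kn^{d-2}.
\end{equation}
Since $\|\phi\|=O(n^d)$ and $\|\ell\|\geq ckn^{d-1}$, we deduce from \eqref{eq:master} that $k=O(n)$.

\begin{claim}\label{claim:tilt}
$k^2n^{d-2}=O(D+n^{d-2})$.
\end{claim}
\begin{proof}
Let $\tilde\ell(x)=x_d+\ell(x)$, so that $\psi-\tilde\ell=\phi-\ell$ and $\Delta\tilde\ell=N+1$. Let $y^*$ be the point of $P(u)$ or $P(v)$ with $y_d^*=0$ and all other coordinates equal. These other coordinates lie in $(0,1)$, and the other two entries of $\omega(y^*)$ are interior. In the corresponding set $H^\pm$, take a small box $U$ of side $\Theta(n)$ about $ny^*$, with respect to the coordinates $y_2,\ldots,y_d$.

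Complete each $y\in U$ to a triple $\omega\in\Omega$ by choosing a second entry $x$ uniformly from a small box of side $\Theta(n)$ about its position in $n\omega(y^*)$, and call the third entry $z$. Then $\chi(x)=\chi(z)=1$, and \eqref{eq:constraint} gives
\[\tilde\ell(y)\leq\psi(y)+|(\phi-\ell)(x)|+|(\phi-\ell)(z)|+2s_\omega.\]
Take expectations and sum over $y\in U$ with $y_d<0$. The terms $\psi(y)$ sum to at most $B$, and each $x$ or $z$ receives total weight $O(1)$. For $y_d>0$ we use instead $\tilde\ell_-\leq|\phi-\ell|$, which holds as $\psi\geq0$. Altogether,
\begin{equation}\label{eq:wedge}
\sum_{y\in U,\ y_d<0}\tilde\ell(y)_++\sum_{y\in U,\ y_d>0}\tilde\ell(y)_-=O(D).
\end{equation}

Let $k'$ be the maximum of $|\ell|$ on the two sets $U\cap\{y_d=0\}$. Normalize $\beta_1=0$. Then $\beta_i=O(k'/n)$ for $i<d$ and $\gamma^\pm=O(k')$. The relation defining $\cN$ gives $\beta_d=O(k'/n)$ too, so $k=O(k')$. At least $cn^{d-2}$ points of one of the two sets have $|\tilde\ell|\geq ck'$. From each of them, take steps $e_1-e_d$ if $\tilde\ell>0$ and steps $e_d-e_1$ if $\tilde\ell<0$. Each step changes $\tilde\ell$ by $O(1)$, since $k=O(n)$. So unless $k'=O(1)$, each of these disjoint paths contributes at least $ck'^2$ to \eqref{eq:wedge}.
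\end{proof}

Now take $m=\floor{un}$. By Claim~\ref{claim:tilt} and \eqref{eq:imbalance}, $|\Sigma(\ell)|=O(\sqrt{Dn^{d-2}}+n^{d-2})$. So \eqref{eq:master} becomes
\[cD\leq M-|C|+KE+Kn^{d-2}.\]
Let $\eps>0$ be a small constant. We distinguish two cases.

\medskip\noindent\underline{Case 1: $D\geq\eps n^{d-1}$}.
Here $cD\leq M-|C|+KE$, so we may assume that $D\leq\eps n^d$. Normalize $\beta_d=0$, and let $T=T(\lambda,\nu)$ with
\[\lambda=\ones-\beta,\qquad\nu=r^-+\gamma^-+\iota\sigma(\lambda).\]
Its tilt is $\tau=O((k+1)/n)$. By Claim~\ref{claim:tilt} we have $\tau^2n^d=O(D)$, and in particular $\tau\leq\tau_0$.

The definition of $T$ removes the heights less than $\tilde\ell(x)$ from the line of $x\in H^-$. By the relation defining $\cN$, it removes the heights at most $\tilde\ell(x)-1$ from the line of $x\in H^+$. So on a fiber with $\chi(x)>0$, the sets $C$ and $T$ differ in at most $g(x)+|(\phi-\ell)(x)|+1$ points. Outside these fibers, $C$ differs from $T_m$ in at most $A+B$ points. Also, outside these fibers $T_m$ differs from $T$ only on the $O((k+1)n^{d-2})$ lines with $x_d$ within $O(k+1)$ of $0$ or $N+1$, and in $O(k+1)$ points on each. Hence $|C\triangle T|=O(D+n^{d-1})$, and (2) holds.

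\medskip\noindent\underline{Case 2: $D<\eps n^{d-1}$}.
Here $k=O(\sqrt n)$, so $\ell$ has slope $o(1)$. Let $U$ be a small central box of $H^-$ of side $\Theta(n)$. The mean of $|\phi-\ell|$ on $U$ is $O(\eps)$, and $\phi$ takes integer values. If $\ell$ varied by more than $1/(10d)$ along the lines of $U$ in some coordinate direction, then a constant proportion of each such line would have $\ell$ at distance at least $1/(100d)$ from $\ZZ$. This is impossible for small $\eps$. So $\ell$ varies by at most $1/10$ on $U$, and $\phi$ takes a single value $j=O(\sqrt n)$ on at least half of $U$.

Replace $m$ by $m+j$, and let $\phi,\ell,k,D$ now refer to the new value. The last coordinate of the index of each line of $Q^-$ has increased by $j$. So $\phi$ now vanishes on half of a box of side $\Theta(n)$ on which $\chi=1$. It follows that $kn^{d-1}=O(\|\phi-\ell\|)=O(D)$. Then $|\Sigma(\ell)|=o(D)$ by \eqref{eq:imbalance}, and \eqref{eq:master} gives $cD\leq|T_m|-|C|+KE$. Also $\|\phi\|=O(D)$, so $|C\triangle T_m|=O(D)$ by \eqref{eq:decomp}. This proves (1).
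\end{proof}

We next record the sizes of the sets $T_m$. Let $G(j)$ count the points of $\{0,\ldots,N\}^d$ with $\sigma(x)<j$. Passing to images and using inclusion--exclusion,
\begin{equation}\label{eq:size}
\begin{split}
|T_m|&=|Q|-G(m-\iota d)-G(dn-2m+1),\\
G(j)&=\sum_{0\leq i<j/(N+1)}(-1)^i\binom di\binom{j-i(N+1)+d-1}{d}.
\end{split}
\end{equation}
By \eqref{eq:layer}, $|T_{m+1}|-|T_m|=n^{d-1}\big(2f_d(2m/n)-f_d(m/n)\big)+O(n^{d-2})$. The function $2f_d(2s)-f_d(s)$ changes sign only at $u$, where its derivative is negative. Summing, we obtain
\begin{equation}\label{eq:concave}
|T_m|\leq M-cn^{d-2}(m-un)^2\qquad\text{whenever }|m-un|\geq K.
\end{equation}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:stability}]
Apply Theorem~\ref{thm:robust} to a sum-free set $S$ of size $M-\delta n^d$, so that $E=0$. Conclusion (1) gives $|S\triangle T_m|=O(\delta n^d)$. Conclusion (2) forces $\delta\geq c/n$, and gives
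\[|S\triangle T_{\floor{un}}|\leq|S\triangle T|+O(\tau n^d+n^{d-1})=O(\sqrt\delta\,n^d).\]
This proves Theorem~\ref{thm:stability}. Taking $\delta=0$ and using \eqref{eq:concave} gives Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:size}]
Let $F(s)=\frac1{d!}\sum_i(-1)^i\binom di(s-i)_+^d$, the distribution function of $f_d$. Here $N+1=n-1$. Expanding the binomial coefficients in \eqref{eq:size} gives
\[G(j)=(n-1)^dF\Big(\frac{j+(d-1)/2}{n-1}\Big)+O(n^{d-2}).\]
For $m=un+O(1)$, the two arguments of $F$ that arise are $u+s$ and $v+s'$, where $s,s'=O(1/n)$ and $2s+s'=(d-1)/(2n-2)$. As $F(u)+F(v)=1-c_d^*$ and $f_d(u)=2f_d(v)=2f_d(2u)$, Taylor expansion gives the first formula. For $d=2$ and $m$ near $4n/5$,
\[|T_m|=n^2-\binom{m-1}{2}-\binom{2n-2m+2}{2}=\frac{3n(n+1)}5+\frac1{40}-\frac52\Big(m-\frac{8n+9}{10}\Big)^2.\]
The distance from $(8n+9)/10$ to the nearest integer is $1/10$, $3/10$ or $1/2$. So the maximum is $\floor{3n(n+1)/5}$, as computed by Cameron~\cite{C02}.
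\end{proof}

\section{Counting}

As in \cite{G04,S08,Gh25}, we combine containers with the observation that one misplaced point forbids many pairs. To reach a constant factor, we will apply the container theorem only inside a region not much larger than the set of misplaced points.

Fix a slab $T=T(\lambda,\nu)$. For $p\in Q$, let $h(p)=1+\min(|\lambda\cdot p-\nu|,|\lambda\cdot p-2\nu|)$. A point $p\in Q\setminus T$ was removed from exactly one of $Q^-$ and $Q^+$. Write its corresponding image as $N\ones-t$, and put
\[\Gamma(p):=\frac{h(p)}n\prod_{i=1}^d(t_i+1).\]

\begin{lem}\label{lem:conflict}
\begin{enumerate}
\item Every $p\in Q\setminus T$ has $\Gamma(p)\geq cn$. If $T$ is straight or $h(p)\geq3$, then $p$ lies in at least $c\Gamma(p)$ Schur triples whose other two entries are in $T$.
\item For each $\Gamma_0\geq1$, there is a set $Y\subseteq Q$ of size $O(\Gamma_0\log^dn)$ containing all Schur triples of $T\cup\setcond{p\in Q\setminus T}{\Gamma(p)\leq\Gamma_0}$.
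\end{enumerate}
\end{lem}
\begin{proof}
In a Schur triple, define the \emph{margin} of a summand $q$ to be $\lambda\cdot q-\nu$, and that of the sum $q$ to be $2\nu-\lambda\cdot q$. The three margins add up to zero. A point $p\notin T$, in the role from which it was removed, has margin $1-h(p)$.

(1) We have $\sigma(t)\geq(u+v-O(\tau_0))n$ and $u+v>1$. So at least two of the $t_i$ exceed $cn$, which gives $\Gamma(p)\geq cn$. Each $y\in\prod_i\{0,\ldots,t_i\}$ gives a Schur triple consisting of $p$, a summand with image $y$, and a third point with image $t-y$. Suppose that the margin of this summand lies in $[0,h(p)-1)$, or in $[0,h(p)-1]$ if $p$ is the sum. Then both of the other points satisfy $\nu\leq\lambda\cdot q<2\nu$, so they lie in $T$. When $p$ is the sum, we use here that $\lambda\cdot p<3\nu$, which holds as $u>d/3$.

The margin vanishes at $y=\alpha t$, for some $\alpha$ bounded away from $0$ and $1$. Take $j$ with $t_j\geq cn$. For each $i\neq j$, choose $y_i$ within a sufficiently small multiple of $n$ from $\alpha t_i$; there are at least $c(t_i+1)$ ways to do so. If $T$ is straight or $h(p)\geq3$, there are then at least $ch(p)$ suitable values of $y_j$. This proves (1).

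(2) For $q\in Q$ and $1\leq j\leq d$, let $\pi_j(q)=h(q)\prod_{i\neq j}(1+\min(q_i,n-q_i))$. Summing over $q_j$ first, we find that $\sum_q1/\pi_j(q)=O(\log^dn)$. So $Y=\setcond{q}{\min_j\pi_j(q)\leq K\Gamma_0}$ has the required size.

Given a Schur triple in the set under consideration, let $p$ be an entry of least margin, taking the sum if all three margins vanish. Then $p\notin T$, so $\Gamma(p)\leq\Gamma_0$. Every entry $q$ of the triple has $h(q)\leq2h(p)$ and $\min(q_i,n-q_i)\leq t_i+2$ for all $i$. Choosing $j$ with $t_j\geq cn$ gives $\pi_j(q)=O(\Gamma(p))$, so $q\in Y$.
\end{proof}

We use the following special case of the container theorem of Saxton and Thomason~\cite[Corollary~3.6]{ST15}; see also Balogh, Morris and Samotij~\cite{BMS15}.

\begin{thm}\label{thm:container}
There is an absolute constant $c_1>0$ with the following property. Suppose that a $3$-uniform hypergraph on a set $Y$ has average degree $\bar d$, and that each pair lies in at most three edges. If $0<\xi\leq c_1$ and $\bar d\xi^2\geq1/c_1$, then there is a family of $\exp(O(|Y|\xi\log(1/\xi)))$ subsets of $Y$, each spanning at most a quarter of the edges, such that every independent set is contained in one of them.
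\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
The \emph{cost} of $C\subseteq Q$ relative to a slab $T$ is $|C\setminus T|$ if $T$ is straight, and $|C\setminus T|+n^{d-1}$ otherwise. Let $a(C)$ be the least cost over all slabs. It is monotone in $C$, and Theorem~\ref{thm:robust} gives
\begin{equation}\label{eq:cost}
|C|\leq M-c\,a(C)+K\Sch(C)/n.
\end{equation}
Half-spaces cut out only $n^{O(1)}$ subsets of $Q$, so there are $n^{O(1)}$ distinct slabs. For the first statement, it therefore suffices to fix $T$ and an integer $a\geq1$, and to show that at most $2^{M-cn/\log n}$ sum-free sets $S$ have $a(S)=a$ with the minimum attained at $T$. Put $\Gamma_0=K_2a\log n$, where $K_2$ is a large constant.

First consider those $S$ for which some $p\in S\setminus T$ has $\Gamma(p)>\Gamma_0$. If $T$ is not straight, then $a\geq n^{d-1}$, which forces $h(p)\geq3$. Each point of $T$ lies in $O(1)$ Schur triples with $p$. So Lemma~\ref{lem:conflict}(1) gives at least $c(\Gamma_0+n)$ disjoint subsets of $T$, each of size one or two, none of which is contained in $S$. Choosing $S\setminus T$ first and using $|T|\leq M$, we see that the number of such $S$ is at most
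\[(|Q|+1)^a\,2^M(3/4)^{c(\Gamma_0+n)}\leq2^{M-cn}.\]

The remaining sets $S$ lie in $C_0=T\cup\setcond{p\in Q\setminus T}{\Gamma(p)\leq\Gamma_0}$. If there are any, then $a\geq cn/\log n$, since either $a\geq n^{d-1}$ or $C_0\neq T$. Take $Y$ from Lemma~\ref{lem:conflict}(2), so that $|Y|=O(a\log^{d+1}n)$. Consider the hypergraph of Schur triples with distinct entries in $Y\cap C_0$. Apply Theorem~\ref{thm:container} with $\xi=n^{-1/5}$ repeatedly, starting from $Y\cap C_0$ and refining each container for as long as it spans more than $\sqrt n\,|Y|$ edges. This takes $O(\log n)$ rounds. Finally, add $C_0\setminus Y$ to each container.

There are $O(|Y|)$ Schur triples in $Y$ with a repeated entry. So we obtain $2^{o(a)}$ sets $C$, each with $\Sch(C)=O(\sqrt n\,|Y|)=o(an)$, such that every remaining $S$ is contained in one of them. If $C\supseteq S$, then $a(C)\geq a$, and so $|C|\leq M-ca$ by \eqref{eq:cost}. The number of remaining sets is therefore at most $2^{M-ca}\leq2^{M-cn/\log n}$. This proves the first statement.

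For $m\neq m'$ we have $|T_m\cap T_{m'}|\leq M-cn^{d-1}$. This follows from \eqref{eq:concave} unless both $m$ and $m'$ are within $\sqrt n$ of $un$, and in that case one of the sets contains a layer of $\Theta(n^{d-1})$ points missing from the other. By inclusion--exclusion, the number of sets contained in some $T_m$ is $\sum_m2^{|T_m|}-o(2^M)$. This sum is at least $2^M$ by Theorem~\ref{thm:main}, and it is $O(2^M)$ by \eqref{eq:concave}.
\end{proof}

\section{Concluding remarks}

The condition $d\geq2$ is needed in Theorems~\ref{thm:main}, \ref{thm:stability} and~\ref{thm:count}, as the odd numbers show. We also require $n$ to be large in terms of $d$, and our compactness arguments do not supply an explicit threshold. We do not know whether this restriction is needed for the value of $M$.

\begin{prob}
Is $M=\max_m|T_m|$ for all $n\geq1$ and $d\geq2$?
\end{prob}

The case $Q=\{0,1\}^d$ is already substantial. It asks for the largest family of sets not containing two disjoint sets together with their union. This was solved by Kleitman~\cite{K68} for $d\equiv1\pmod3$, and by Frankl and Kupavskii~\cite{FK19} for large $d$ in the other residue classes.

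\end{document}
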